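\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[The dimension of compact connected planes and polygons]{The dimension of compact connected projective planes and generalized polygons}
\author{Claude}
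\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact connected projective plane, and more generally every compact connected generalized polygon, has finite covering dimension. Hence such a plane has dimension $2$, $4$, $8$ or $16$, and compact connected generalized $m$-gons exist only for $m=3,4,6$. These conclusions were obtained in \cite{Lo,Kn,Kr} under the assumption that the dimension is finite.
\end{abstract}

\maketitle

\section{Introduction}

A projective plane is \emph{compact} if its points and its lines form compact Hausdorff spaces and incidence is a closed relation. The planes over the reals, the complex numbers, the quaternions and the octonions are connected examples, and there are many non-classical ones \cite{CPP}. Compact generalized polygons are defined in the same way (see Preliminaries). All known connected examples are manifolds. What the axioms give directly is much weaker: the lines are metrizable, homogeneous and locally contractible, and so is the Hilbert cube.

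The general theory has therefore been developed under an extra hypothesis, namely that the covering dimension is finite. Under it, R.~L\"owen \cite{Lo} proved that the lines of a compact connected plane are homology manifolds of dimension $1$, $2$, $4$ or $8$. N.~Knarr \cite{Kn} showed that a compact connected $m$-gon whose point rows and line pencils are manifolds has $m\in\{3,4,6\}$. Building on \cite{GK}, L.~Kramer \cite{Kr} extended this analogue of the Feit--Higman theorem to all finite-dimensional polygons. The hypothesis enters these arguments at the very start, where it turns locally contractible spaces into Euclidean neighbourhood retracts. Whether it always holds is an old problem (see \cite[Ch.\,5]{CPP} and \cite{Kr}). It does if the automorphism group is flag-transitive \cite{GKK}. To the best of our knowledge the general case has remained open, even for planes.

\medskip
\emph{We show that every compact connected generalized polygon, and in particular every compact connected projective plane, is finite-dimensional (Theorem \ref{polygons}).}

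\medskip
Our use of H-spaces has a precedent in work of E.~Baro \cite{B} on o-minimal groups. Since Lie theory is not at his disposal, he keeps only the H-space structure of the group. He moves this structure to a finite polyhedron by the comparison theorem of \cite{BO}, applies there a theorem of W.~Browder \cite{Br} on H-spaces with finitely generated homology, and carries the conclusion back. What we lack is dimension theory, and we likewise keep only the H-space structure of an affine line, together with its dilations. But a line is not known to be triangulable, so the comparison with polyhedra has to be proved. This is the main part of the paper.

In Section \ref{s:homology} we use the H-space structure and finite generation to see that a line is either acyclic or has the homology of a sphere. A fixed point theorem of R.~Cauty \cite{C} excludes the first case (Proposition \ref{sphere}).

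In Section \ref{s:comparison} we prove the comparison theorem: a line and its singular complex have the same generalized cohomology (Theorem \ref{comparison}). The translations yield a transfer map from a finite polyhedron, to which we apply the nilpotence theorem of A.~Mathew, N.~Naumann and J.~Noel \cite{MNN}. It follows that a suspension of the line has a map of degree one to a sphere.

In Section \ref{s:dimension} we translate and shrink this one map to bound the covering dimension (Theorem \ref{main}). Section \ref{s:polygons} contains the application to planes and polygons.

\section{Preliminaries}\label{preliminaries}

Maps between spaces are continuous, $\dim$ is the covering dimension, and $H_*$ is singular homology. The one-point compactification of a locally compact space $X$ is $X^+=X\cup\{\infty\}$, pointed at $\infty$.

Let $X$ be a locally compact second countable Hausdorff space and let $0\in X$. We call $(X,0)$ a \emph{contractive right loop} if it is equipped with the following data:
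\begin{enumerate}
\item[(T)] a homeomorphism $(x,y)\mapsto(x,y\ominus x)$ of $X\times X$ such that $x\ominus x=0$ and $y\ominus 0=y$;
\item[(D)] a homotopy $h_t:X\to X$, $t\in[0,1]$, fixing $0$, such that $h_0$ is constant, $h_1=\id$, and $h_t$ is a homeomorphism for all $t>0$.
\end{enumerate}
We write $(x,v)\mapsto(x,v\oplus x)$ for the inverse of the map in (T). Then $0\oplus x=x=x\oplus0$, so $X$ is an H-space. Note that $y\ominus x=0$ if and only if $y=x$. For compact $A\subseteq X$ the map in (T) restricts to a homeomorphism, hence a proper map, of $A\times X$. Therefore the convention $\infty\ominus x=\infty\oplus x=\infty$ extends both operations to continuous maps $X^+\times X\to X^+$. If $X$ is a contractive right loop then so is $X\times\R^k$.

An \emph{H-line} is a compact connected metrizable space $L$ with more than one point such that, for any two distinct points $0,\infty\in L$, the pair $(L\setminus\{\infty\},0)$ can be made into a contractive right loop. We will see in Lemma \ref{panels} that the lines of our geometries are H-lines. By (D), the complement of any point of $L$ is contractible. Moreover, $L$ is path-connected and \emph{locally contractible}: each neighbourhood $U$ of a point contains a smaller one which contracts inside $U$ to that point. Thus the following classical result applies.

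\begin{fact}\cite[\S II.17, \S III.1]{Bre}, \cite[Ch.\,V]{Hu}\label{fg}
Let $Z$ be compact, metrizable and locally contractible. Then each $H_i(Z;\Z)$ is finitely generated, and the \v{C}ech group $[Z,K(\Z,i)]$ maps isomorphically onto the singular cohomology group $H^i(Z;\Z)$.
\end{fact}

A space $Z$ is \emph{locally equiconnected} if there are a neighbourhood $U$ of the diagonal of $Z\times Z$ and a map $\lambda:U\times[0,1]\to Z$ with $\lambda(x,y,0)=x$, $\lambda(x,y,1)=y$ and $\lambda(x,x,t)=x$. Cauty proved the Lefschetz--Hopf theorem for compact self-maps of locally equiconnected metrizable spaces. We need one case of it.

\begin{fact}\cite{C}\label{cauty}
Let $Z$ be a non-empty compact metrizable locally equiconnected space with $\widetilde H_*(Z;\Q)=0$. Then every map $Z\to Z$ has a fixed point.
\end{fact}

We will estimate dimension through Alexandroff's criterion. Put $I=[-1,1]$.

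\begin{fact}\cite{E}\label{alexandroff}
A compact metrizable space $A$ has $\dim A<j$ if and only if, for every map $F:A\to I^j$, the restriction of $F$ to $F^{-1}(\partial I^j)$ extends to a map $A\to\partial I^j$.
\end{fact}

Next we recall some stable homotopy theory. We write $\Sp$ for the sphere spectrum, $\Sp^n$ for its $n$-th suspension, and $E^M$ for the spectrum of unpointed maps from a complex $M$ to a spectrum $E$. For a metrizable space $Z$, let $\Sh(Z)$ be the stable symmetric monoidal $\infty$-category of sheaves of spectra on $Z$. We do \emph{not} hypercomplete, so a non-zero sheaf may have all its stalks zero. The constant sheaf with value $E$ is $E_Z$, and its spectrum of global sections is $\Gamma(Z;E)$. The unit of $\Sh(Z)$ is $\Sp_Z$.

\begin{fact}\label{sheaves}
Let $Z$ be a metrizable space.
\begin{enumerate}[(1)]
\item \cite[Thm.\,7.1.0.1]{HTT} There is a bijection $\pi_0\Gamma(Z;E)\simeq[Z,\Omega^\infty E]$, natural in $Z$ and $E$, where $\Omega^\infty E$ is taken to be a CW complex. If $Z$ is a finite polyhedron then $\Gamma(Z;E)\simeq E^Z$.
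\item \cite[\S 7.3.1]{HTT}, \cite{V} For a map $f$ of compact metrizable spaces, $f_*$ commutes with base change, and $f_*\mathcal F\otimes\mathcal G\simeq f_*(\mathcal F\otimes f^*\mathcal G)$.
\item \cite[Thm.\,7.2.3.6, Cor.\,7.2.1.12]{HTT} If $\dim Z<\infty$, then a sheaf on $Z$ with zero stalks is zero.
\item \cite[\S A.3]{HA} The presheaf $U\mapsto E^{\Sing U}$ is a sheaf.
\end{enumerate}
\end{fact}

The following was conjectured by J.\,P.~May.

\begin{fact}\cite{MNN}\label{may}
Let $R$ be an $E_\infty$-ring spectrum. Then every element in the kernel of the Hurewicz map $\pi_*R\to\pi_*(R\otimes H\Z)$ is nilpotent.
\end{fact}

It remains to introduce the geometries. For $m\geq3$, a \emph{generalized $m$-gon} is a bipartite graph of diameter $m$ and girth $2m$ in which each vertex has at least three neighbours. Its two kinds of vertices are called points and lines, and the case $m=3$ is that of projective planes. The set $L_u$ of neighbours of a vertex $u$ is a \emph{panel}; it is a \emph{point row} if $u$ is a line and a \emph{line pencil} if $u$ is a point. The polygon is \emph{compact} if the points and the lines form compact Hausdorff spaces and adjacency is closed. It is \emph{connected} if the point space is.

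\begin{fact}\cite[\S 1]{GKK}, \cite[Ch.\,2]{Kr}\label{basic}
In a compact connected generalized $m$-gon, the point and line spaces are metrizable and the panels are path-connected. Each vertex has an open neighbourhood homeomorphic to a product of $m-1$ panels, each with one point removed.
\end{fact}

For planes this is contained in \cite[\S\S 41--42]{CPP}.

\section{The homology of an H-line}\label{s:homology}

In finite dimension, the local homology of a line is found from general theorems on homogeneous neighbourhood retracts. These fail for the Hilbert cube, whose local homology vanishes. We use the H-space structure instead, through a version of the rotation trick of \cite{A}.

\begin{lemma}\label{rotation}
Let $(X,0)$ be a contractive right loop and let $F$ be a field. Then $V=H_*(X,X\setminus\{0\};F)$ has total dimension at most $1$.
\end{lemma}
\begin{proof}
Consider the following three homotopies of self-maps of $X\times X$:
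$$(x,\ y\ominus h_t(x)),\qquad (h_t(y\ominus x)\oplus x,\ y\ominus x),\qquad (y,\ h_{1-t}(y)\ominus x).$$
They lead successively from $(x,y)$ to $(x,y\ominus x)$, to $(y,y\ominus x)$, and to $(y,\iota(x))$, where $\iota(x)=0\ominus x$. At every time the preimage of $(0,0)$ is exactly $\{(0,0)\}$. By the K\"unneth formula we get
$$a\otimes b=\pm\, b\otimes\iota_*(a)$$
for all homogeneous $a,b\in V$. If $a$ and $b$ are non-zero, this forces them to be proportional.
\end{proof}

\begin{lemma}\label{nofixed}
An H-line $L$ is locally equiconnected and has a self-map without fixed points.
\end{lemma}
\begin{proof}
Take $p_1\neq p_2$ in $L$. On the contractive right loop $K_i=L\setminus\{p_i\}$, the formula $\lambda_i(x,y,t)=h_t(y\ominus x)\oplus x$ gives a path from $x$ to $y$, constant if $x=y$. Let $\rho:L\to[0,1]$ be a map equal to $0$ on an open set $U_1\ni p_1$ and to $1$ on an open set $U_2\ni p_2$. Put
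$$\alpha(x,y,t)=\begin{cases}\lambda_1(x,y,t\rho(x))&\text{if }x,y\in K_1,\\ x&\text{if }x\in U_1.\end{cases}$$
Where this is defined, write $z=\alpha(x,y,1)$ and put
$$\beta(x,y,t)=\begin{cases}\lambda_2(z,y,t)&\text{if }z,y\in K_2,\\ y&\text{if }x\in U_2.\end{cases}$$
In each definition the two conditions are open and cover the diagonal, and the two formulas agree on the overlap (note that $z=y$ if $x\in U_2$). The concatenation of $\alpha$ and $\beta$ shows that $L$ is locally equiconnected.

Now rename $0=p_1$ and $\infty=p_2$, and use the operations of $(L\setminus\{\infty\},0)$. Let $k_t$ be a homotopy of $L\setminus\{0\}$ with $k_0\equiv\infty$ and $k_1=\id$. For $x\neq0,\infty$ define
$$\sigma(x)=k_{\rho(x)}(0\ominus x)\oplus x.$$
Since $k_{\rho(x)}(0\ominus x)\neq0$, we have $\sigma(x)\neq x$. Moreover, $\sigma(x)=\infty$ for $x$ near $0$, and $\sigma(x)=0$ for $x$ near $\infty$. So $\sigma$ extends to a self-map of $L$ which exchanges $0$ and $\infty$, and has no fixed point.
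\end{proof}

\begin{proposition}\label{sphere}
An H-line $L$ has the integral homology of a sphere $S^n$ for some $n\geq1$.
\end{proposition}
\begin{proof}
Fix $0\neq\infty$ in $L$ and let $K=L\setminus\{\infty\}$. As $L\setminus\{0\}$ is contractible, excision gives $\widetilde H_*(L;F)\simeq H_*(K,K\setminus\{0\};F)$ for every field $F$. By Lemma \ref{rotation} this has dimension at most $1$. The groups $H_i(L;\Z)$ are finitely generated by Fact \ref{fg}, and a summand $\Z/p^j$ would contribute two dimensions over $\mathbb F_p$. Hence $\widetilde H_*(L;\Z)$ is free of rank at most $1$. The rank is not $0$, by Lemma \ref{nofixed} and Fact \ref{cauty}. Finally, $n\geq1$ because $L$ is path-connected.
\end{proof}

This is our only use of Fact \ref{cauty}.

\section{Comparison with polyhedra}\label{s:comparison}

Ordinary cohomology alone cannot bound the dimension of a compact space. A.~Dranishnikov \cite{D} constructed an infinite-dimensional compactum of finite cohomological dimension. Earlier, D.~Kahn \cite{Ka} had found a compactum with trivial \v{C}ech cohomology that maps essentially to a sphere. We now show that for an H-line no generalized cohomology theory sees more than the singular complex.

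We begin with a formal consequence of Fact \ref{may}. The idea of combining that theorem with a transfer to obtain descent appears in \cite{CMNN}, in the context of algebraic K-theory.

\begin{lemma}\label{descent}
Let $\mathcal C$ be a stable symmetric monoidal $\infty$-category with unit $\one$, whose tensor product is exact in each variable. Let $W$ be a finite spectrum and $w\in\pi_0W$, and assume that some map $W\to H\Z$ sends $w$ to $1$. Suppose that $\one\otimes w:\one\to\one\otimes W$ factors through an object $\mathcal E$. Then $\mathcal E\otimes\mathcal N\simeq0$ implies $\mathcal N\simeq0$, for every $\mathcal N\in\mathcal C$.
\end{lemma}
\begin{proof}
Suppose that $\mathcal E\otimes\mathcal N\simeq0$. Passing to the full stable subcategory generated under tensor products by $\one$, $\mathcal E$ and $\mathcal N$, we may assume that $\mathcal C$ is small. The objects $\mathcal F$ with $\mathcal F\otimes\mathcal N\simeq0$ form a thick tensor ideal $\mathcal T$ containing $\mathcal E$. The Verdier quotient $\mathcal C/\mathcal T$ is again stable and symmetric monoidal, and the quotient functor is exact and symmetric monoidal \cite[Thms.\,I.3.3, I.3.6]{NS}. Thus the endomorphism spectrum $R$ of its unit is an $E_\infty$-ring.

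Since $W$ is finite, the spectrum of maps $\one\to\one\otimes W$ in $\mathcal C/\mathcal T$ is $R\otimes W$. The map $\one\otimes w$ factors through an object of $\mathcal T$, so $1\otimes w=0$ in $\pi_0(R\otimes W)$. Applying $W\to H\Z$, we see that $1\in\pi_0R$ lies in the kernel of the Hurewicz map. By Fact \ref{may} it is nilpotent, so $R\simeq0$. Hence $\one$ vanishes in $\mathcal C/\mathcal T$. As $\mathcal T$ is thick, $\one\in\mathcal T$, that is, $\mathcal N\simeq0$.
\end{proof}

The translations of an H-line provide such a factorization. The construction is an integration along the fibre, in the spirit of the transfer of \cite{BG}.

\begin{proposition}\label{stalks}
Let $L$ be an H-line. If all stalks of $\mathcal N\in\Sh(L)$ are zero, then $\mathcal N\simeq0$.
\end{proposition}
\begin{proof}
It suffices to show that $\mathcal N$ vanishes on a neighbourhood of an arbitrary point $0\in L$. Choose $\infty\neq0$ and make $K=L\setminus\{\infty\}$ into a contractive right loop with neutral element $0$.

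Let $n$ be as in Proposition \ref{sphere}. Choose a finite polyhedron $M$, a map $g:M\to L$ and a class $z\in H_n(M;\Z)$ such that $g_*z$ generates $H_n(L;\Z)$. By Fact \ref{fg} there is a map $\theta:L\to K(\Z,n)$ whose class takes the value $1$ on $g_*z$. Since $L$ is compact, $\theta$ lands in a finite connected pointed subcomplex $P$ of $K(\Z,n)$. Put
$$Y=\Sigma^\infty P,\qquad W=Y^M.$$
Both spectra are finite. The map $\theta\circ g:M\to P$ defines an element $w\in\pi_0W$. The composite
$$W=Y^M\longrightarrow(\Sigma^nH\Z)^M\longrightarrow H\Z,$$
where the first arrow comes from $P\subseteq K(\Z,n)$ and the second is evaluation on $z$, sends $w$ to $1$.

By Fact \ref{sheaves}(1) we can regard $\theta$ as a morphism $\Sp_L\to Y_L$. Its restriction to $L\setminus\{0\}$ is null, because this set is contractible and $P$ is connected. Let $i$ and $j$ be the inclusions of $\{0\}$ and $L\setminus\{0\}$ in $L$. The cofibre sequence $j_!\Sp_{L\setminus\{0\}}\to\Sp_L\to i_*\Sp$ then gives a factorization of $\theta$ as
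\begin{equation}\label{e:thom}
\Sp_L\longrightarrow i_*\Sp\longrightarrow Y_L.
\end{equation}

Let $A\subseteq K$ be a compact neighbourhood of $0$. Let $\pi:A\times M\to A$ be the projection, and consider
$$\delta:A\times M\to L,\qquad\delta(x,\mu)=g(\mu)\ominus x.$$
The set $Z=\delta^{-1}(0)=\{(x,\mu):g(\mu)=x\}$ is homeomorphic to the closed subset $g^{-1}(A)$ of $M$. In particular, $Z$ is compact and finite-dimensional. Write $q:Z\to A$ for the restriction of $\pi$. We apply $\pi_*\delta^*$ to \eqref{e:thom} and precompose with the unit $\Sp_A\to\pi_*\Sp_{A\times M}$. By base change we obtain morphisms
\begin{equation}\label{e:transfer}
\Sp_A\longrightarrow q_*\Sp_Z\longrightarrow\pi_*Y_{A\times M}\simeq W_A.
\end{equation}
Their composite is a section of the constant sheaf $W_A$. Since $\delta(0,-)=g$, its germ at $0$ is $w$. So it agrees with the constant section $w$ on a neighbourhood of $0$. Again by base change, \eqref{e:transfer} is compatible with shrinking $A$, and we may assume that the composite is $\Sp_A\otimes w$.

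The sheaf $q^*(\mathcal N|_A)$ has zero stalks, so it is zero by Fact \ref{sheaves}(3). Therefore
$$q_*\Sp_Z\otimes\mathcal N|_A\simeq q_*q^*(\mathcal N|_A)\simeq0.$$
Lemma \ref{descent}, with $\mathcal C=\Sh(A)$ and $\mathcal E=q_*\Sp_Z$, gives $\mathcal N|_A\simeq0$.
\end{proof}

\begin{remark}
The finiteness of $W$ is what makes Lemma \ref{descent} applicable. It holds because a single class $\theta$, defined on a compact space, is moved to every point by the translations.
\end{remark}

\begin{theorem}\label{comparison}
Let $L$ be an H-line. Then there is an equivalence $\Gamma(L;E)\simeq E^{\Sing L}$, natural in the spectrum $E$.
\end{theorem}
\begin{proof}
By Fact \ref{sheaves}(4), the constant maps induce a morphism from $E_L$ to the sheaf $U\mapsto E^{\Sing U}$. It is an equivalence on stalks because $L$ is locally contractible. Its fibre is then zero by Proposition \ref{stalks}, and we take global sections.
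\end{proof}

\begin{corollary}\label{degreeone}
Let $L$ be an H-line. For some $k,N\geq1$ there are pointed maps $G:S^N\to S^k\wedge L$ and $\tau:S^k\wedge L\to S^N$ such that $\tau\circ G$ has degree one.
\end{corollary}
\begin{proof}
Let $n$ be as in Proposition \ref{sphere} and let $L'=|\Sing L|$. For $k\geq1$ the complex $S^k\wedge L'$ is simply-connected and has the homology of $S^{n+k}$, so it is homotopy equivalent to $S^{n+k}$. Consequently the unit $\Sp^n\to\Sigma^nH\Z$ induces an isomorphism $\pi_0(\Sp^n)^{L'}\to\pi_0(\Sigma^nH\Z)^{L'}$. By Theorem \ref{comparison} and Fact \ref{sheaves}(1), the map
$$[L,\Omega^\infty\Sp^n]\longrightarrow[L,K(\Z,n)]$$
is bijective. So, by Fact \ref{fg}, a generator of $H^n(L;\Z)$ lifts to a map $L\to\Omega^\infty\Sp^n$. The target is connected, and by Borsuk's homotopy extension theorem we may take the lift to be pointed. View it as a map to $\bigcup_k\Omega^kS^{n+k}$. By compactness it lands in $\Omega^kS^{n+k}$ for some $k\geq1$. Let $N=n+k$ and let $\tau:S^k\wedge L\to S^N$ be its adjoint.

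Let $G$ be the composite $S^N\simeq S^k\wedge L'\to S^k\wedge L$. By construction, the fundamental class of $S^N$ pulls back along $\tau$ to a generator of $H^N(S^k\wedge L';\Z)$. Hence $\tau\circ G$ has degree $\pm1$, and we correct the sign by a reflection.
\end{proof}

\section{Finite dimension}\label{s:dimension}

Theorem \ref{comparison} is a stable statement, while Fact \ref{alexandroff} concerns actual maps to spheres. The dilations bridge this gap. They let us use the map $\tau$ at every scale, so that the number of suspensions stays bounded. We then absorb these suspensions into further coordinates of the cube.

\begin{proposition}\label{bound}
Let $X$ be a contractive right loop and let $N\geq1$. Suppose that $G:S^N\to X^+$ and $\tau:X^+\to S^N$ are pointed maps and that $\tau\circ G$ has degree one. Then $\dim X\leq2N+1$.
\end{proposition}
\begin{proof}
We identify $S^j$ with $(\R^j)^+$, write $*$ for its base point, and give $\R^j$ the maximum norm. For $r>0$ let $c_r:\R^j\to S^j$ send $v$ to $v/(r-|v|)$ if $|v|<r$, and to $*$ otherwise. After composing $\tau$ with a degree one map that collapses a neighbourhood of $*$, we may assume that $\tau=*$ outside a compact set $C\subseteq X$.

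By the countable sum theorem it is enough to show that $\dim A\leq2N+1$ for each compact $A\subseteq X$. With a view to Fact \ref{alexandroff}, take a map
$$F=(f,g,e):A\to I^{N+1}\times I^N\times I.$$

\begin{claim}\label{c:T}
There are maps $T:A\times S^N\to S^N$ and $f':S^N\to\R^{N+1}\setminus\{0\}$ such that
\begin{enumerate}[(a)]
\item $T$ is homotopic to $(x,s)\mapsto s$ through maps sending $A\times\{*\}$ to $*$;
\item if $T(x,s)\neq*$, then $|f'(s)-f(x)|<1/2$.
\end{enumerate}
\end{claim}
\begin{proof}
Extend $f$ to a map $X^+\to I^{N+1}$. Since $A$ and $C$ are compact and $h_0\equiv0$, there is $t>0$ such that
$$|f(v\oplus x)-f(x)|<1/4\qquad\text{for all }x\in A,\ v\in h_t(C).$$
Let $h$ be the extension of $h_t$ to a homeomorphism of $X^+$. For $x\in X$ and $s\in S^N$ put
$$T(x,s)=\tau\big(h^{-1}(hG(s)\ominus x)\big).$$
Then $T(x,*)=*$ and $T(0,-)=\tau\circ G$. As $X$ contracts to $0$ and $\tau\circ G$ is pointed homotopic to the identity, (a) follows.

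Since $\dim S^N<N+1$, there is a map $f':S^N\to\R^{N+1}$ which omits $0$ and is within $1/4$ of $f\circ h\circ G$. If $x\in A$ and $T(x,s)\neq*$, then $hG(s)=v\oplus x$ for some $v\in h_t(C)$. This gives (b).
\end{proof}

Call a map $A\times S^N\to S^{N+1}\wedge S^N=S^{2N+1}$ \emph{admissible} if it sends $(x,s)$ to $*$ whenever $|f(x)|=1$ or $s=*$.

\begin{claim}\label{c:null}
There is a homotopy $\Phi_t$, $t\in[-1,1]$, of admissible maps with $\Phi_{-1}(x,s)=c_1(f(x))\wedge s$ and $\Phi_1\equiv*$.
\end{claim}
\begin{proof}
Decreasing the radius from $1$ to $1/2$ and then using Claim \ref{c:T}(a), we deform $c_1(f(x))\wedge s$ admissibly into $c_{1/2}(f(x))\wedge T(x,s)$. We continue with
$$c_{1/2}\big((1-\lambda)f(x)+\lambda f'(s)\big)\wedge T(x,s),\qquad0\leq\lambda\leq1,$$
and then with
$$c_r(f'(s))\wedge T(x,s),$$
where $r$ decreases from $1/2$ to a positive number $r_0\leq\min|f'|$. The last map is constant. These two homotopies are admissible. Indeed, $T(x,*)=*$; and if $|f(x)|=1$ and $T(x,s)\neq*$, then by Claim \ref{c:T}(b) all points of the segment from $f(x)$ to $f'(s)$ have norm greater than $1/2$.
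\end{proof}

Now define
$$\Psi:A\to S^{2N+1},\qquad\Psi(x)=\Phi_{e(x)}\big(x,c_1(g(x))\big).$$
Let $\kappa:\partial I^{2N+2}\to S^{2N+1}$ send $(a,b,-1)$ to $c_1(a)\wedge c_1(b)$ and all other faces to $*$. It maps one open face homeomorphically onto $S^{2N+1}\setminus\{*\}$, so it is a homotopy equivalence.

Let $B=F^{-1}(\partial I^{2N+2})$ and $x\in B$. If $e(x)=-1$, then $\Psi(x)=c_1(f(x))\wedge c_1(g(x))$. If $e(x)=1$, $|f(x)|=1$ or $|g(x)|=1$, then $\Psi(x)=*$ by Claim \ref{c:null}. Thus $\Psi|_B=\kappa\circ F|_B$. Composing with a homotopy inverse of $\kappa$, we find that $F|_B:B\to\partial I^{2N+2}$ is homotopic to a map which extends to $A$. By Borsuk's homotopy extension theorem, $F|_B$ itself extends. Fact \ref{alexandroff} yields $\dim A<2N+2$.
\end{proof}

\begin{theorem}\label{main}
Every H-line has finite covering dimension.
\end{theorem}
\begin{proof}
Let $L$ be an H-line, pointed at some $\infty\in L$, and take $k$, $N$, $G$ and $\tau$ as in Corollary \ref{degreeone}. The space $X=\R^k\times(L\setminus\{\infty\})$ is a contractive right loop with $X^+=S^k\wedge L$. By Proposition \ref{bound} we have $\dim X\leq2N+1$. The same bound holds for the closed subspace $L\setminus\{\infty\}$ of $X$, and then for $L$ by the countable sum theorem.
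\end{proof}

\section{Planes and polygons}\label{s:polygons}

In a projective plane, (T) and (D) come from the addition and the multiplication of a coordinatizing ternary field. The corresponding operations for polygons are found in \cite{GKK,Kr}. We construct them here in the exact form that we need.

\begin{lemma}\label{panels}
Every panel of a compact connected generalized $m$-gon is an H-line.
\end{lemma}
\begin{proof}
Let $d$ be the graph distance. If $d(u,v)=m-1$, let $\pr_u(v)$ be the unique neighbour of $u$ at distance $m-2$ from $v$. On the set of such pairs, $(u,v)\mapsto\pr_u(v)$ has closed graph and compact target, so it is continuous. If $u$ and $v$ are \emph{opposite}, that is, $d(u,v)=m$, then $\pr_v:L_u\to L_v$ and $\pr_u:L_v\to L_u$ are mutually inverse homeomorphisms.

By Fact \ref{basic}, a panel $L=L_u$ is compact, connected and metrizable. Take $0\neq\infty$ in $L$ and put $K=L\setminus\{\infty\}$. Choose a path without backtracking
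$$u_0=u,\quad u_1=\infty,\quad u_2,\quad u_3,\quad\ldots,\quad u_m.$$
Then $u_m$ is opposite to $u$. For $x\in K$ put $w(x)=\pr_{u_m}(x)$. Since $w(x)\neq u_{m-1}$, the path $u_1,\ldots,u_m,w(x)$ has no backtracking. Hence $w(x)$ is opposite to $\infty$, and
$$\pr_{u_2}(w(x))=u_3,\qquad\pr_{w(x)}(u_2)=u_m.$$
For $a\in L_\infty\setminus\{u\}$ put $v(x,a)=\pr_{w(x)}(a)$. This vertex is opposite to every neighbour of $\infty$ other than $a$, and in particular to $u$. Define
$$\phi_{x,a}(y)=\pr_{u_2}\big(\pr_{v(x,a)}(y)\big).$$

If $a\neq u_2$, then $\phi_{x,a}$ is a homeomorphism $L\to L_{u_2}$ with inverse $\pr_u\circ\pr_{v(x,a)}$. It fixes $\infty$. It sends $x$ to $u_3$, because $\pr_{v(x,a)}(x)=w(x)$. If $a=u_2$, then $v(x,a)=u_m$, so $\phi_{x,a}(y)$ is still defined for $y\in K$ and equals $u_3$. All projections here are taken at distance $m-1$. Therefore $\phi_{x,a}(y)$ and $\phi_{x,a}^{-1}(y)$ are jointly continuous in $(x,a,y)$ on the domains just described.

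By Fact \ref{basic} there is an injective path $t\mapsto a_t$ in $L_\infty$ with $a_0=u_2$. Shortening it, we may assume that it avoids $u$. Then
$$y\ominus x=\phi_{0,a_1}^{-1}\big(\phi_{x,a_1}(y)\big),\qquad h_t(y)=\phi_{0,a_1}^{-1}\big(\phi_{0,a_t}(y)\big)$$
satisfy (T) and (D) on $K$.
\end{proof}

\begin{theorem}\label{polygons}
The point space and the line space of a compact connected generalized polygon have finite covering dimension. In particular, this holds for every compact connected projective plane.
\end{theorem}
\begin{proof}
The panels are finite-dimensional by Lemma \ref{panels} and Theorem \ref{main}. By Fact \ref{basic} and compactness, each of the two spaces is covered by finitely many open sets that embed in finite products of panels.
\end{proof}

Thus the finite-dimensional theory applies to all compact connected polygons. We recall its main result.

\begin{fact}\cite{Lo,Kn,GK,Kr}\label{finite}
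Consider a compact connected generalized $m$-gon of finite dimension, with point rows of dimension $p$ and line pencils of dimension $q$. Then the point rows and line pencils are absolute neighbourhood retracts and homology manifolds, homotopy equivalent to $S^p$ and $S^q$ respectively, and $m\in\{3,4,6\}$. If $m=3$, then $p=q\in\{1,2,4,8\}$ and the point space has dimension $2p$.
\end{fact}

Together with Theorem \ref{polygons} this gives the following two statements.

\begin{corollary}
Every compact connected projective plane has dimension $2$, $4$, $8$ or $16$. Its lines are homology manifolds, homotopy equivalent to $S^1$, $S^2$, $S^4$ or $S^8$ respectively.
\end{corollary}

\begin{corollary}
If a compact connected generalized $m$-gon exists, then $m\in\{3,4,6\}$.
\end{corollary}

Our methods do not distinguish a homology manifold from a manifold. So the following classical question (see \cite[Ch.\,5]{CPP}) is not answered here, although it now concerns only Euclidean neighbourhood retracts.

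\begin{qn}
Is every line of a compact connected projective plane homeomorphic to a sphere?
\end{qn}

\end{document}
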